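\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}} \def\R{\mathbb{R}} \def\C{\mathbb{C}}
\def\HH{\mathbb{H}} \def\T{\mathbb{T}} \def\PP{\mathbb{P}}
\def\G{\Gamma} \def\g{\gamma} \def\S{\Sigma} \def\L{\Lambda}
\def\what{\widehat} \def\wti{\widetilde}
\def\Zh{\what{\Z}} \def\Zx{\what{\Z}^\times}
\def\GG{\mathcal{G}} \def\XX{\mathcal{X}} \def\YY{\mathcal{Y}}
\def\hgt{\operatorname{ht}} \def\dist{\operatorname{dist}}
\def\gl{\operatorname{GL}} \def\hom{\operatorname{Hom}}

\begin{document}
\title[Profinite fibrations and the Thurston norm]{Profinite fibrations of $3$-manifolds and the Thurston norm without regularity}
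\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every isomorphism between the profinite completions of the groups of two aspherical 3-manifolds gives rise to a rational isometry of the Thurston norms which has determinant $\pm1$ and matches the fibered classes. This removes the regularity hypothesis from a theorem of Boileau and Friedl. In general no integral isometry exists, even for two-component links. We also determine all epimorphisms from the profinite completion onto $\Zh$ whose kernel is finitely generated. For a hyperbolic 3-manifold they are exactly the unit multiples of the primitive fibered classes.
\end{abstract}

\maketitle

\section{Introduction}

We are interested in what the finite quotients of the group of a 3-manifold $N$, or equivalently its profinite completion $\what{\pi_1(N)}$, reveal about the surfaces in $N$. All our 3-manifolds are compact, connected and orientable, and their boundary is a possibly empty union of tori.

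The \emph{Thurston norm} $x_N(\phi)$ of $\phi\in H^1(N;\Z)$ is the minimum of $\sum_i\max\{-\chi(\S_i),0\}$ over all properly embedded surfaces $\bigsqcup_i\S_i$ dual to $\phi$. It extends to a seminorm on $H^1(N;\R)$, see \cite{Th86}. A real class is \emph{fibered} if it contains a closed 1-form without zeros. For an integral class this means that it comes from a fibration over $S^1$.

An isomorphism $f\colon\what{\pi_1(N_1)}\to\what{\pi_1(N_2)}$ is called \emph{regular} if the map it induces on abelianizations is the completion of an isomorphism $H_1(N_1;\Z)\to H_1(N_2;\Z)$. Boileau--Friedl \cite[Theorem~1.1]{BF15} proved that a regular isomorphism between the completed groups of aspherical 3-manifolds preserves the Thurston norm and the fibered classes.

Since then Jaikin-Zapirain \cite{JZ20} has shown that the existence of a fibration is a profinite invariant. Liu \cite{Li23} proved that for hyperbolic manifolds every isomorphism is regular up to a scalar in $\Zx$, and he deduced the invariance of the norm and of the fibered classes in that case. For nonpositively curved manifolds he obtained a correspondence between the cones on the faces of the norm balls, but not between the values of the norms. Recently Xu \cite{Xu26} showed that hyperbolic 3-manifold groups are profinitely rigid among themselves, see also \cite{Han26} on regularity. On the other hand, Seifert, graph and mixed manifolds with different groups can have the same completion \cite{He14,Wi18a,Xu25}, and there regularity fails.

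Our main theorem makes no assumption on the isomorphism. We call $x_N$ \emph{decomposable} if there is a splitting $H^1(N;\Q)=A\oplus B$ such that $x_N(a+b)=x_N(a)+x_N(b)$ for all $a\in A$, $b\in B$, and such that $x_N$ is identically zero on neither summand.

\begin{theorem}\label{mainthm}
Let $N_1$ and $N_2$ be aspherical 3-manifolds and let $f\colon\what{\pi_1(N_1)}\to\what{\pi_1(N_2)}$ be any isomorphism. There is an isomorphism
\[\Phi\colon H^1(N_2;\Q)\to H^1(N_1;\Q),\]
of determinant $\pm1$ with respect to bases of the integral cohomology groups, such that for every $\phi\in H^1(N_2;\R)$ we have $x_{N_1}(\Phi\phi)=x_{N_2}(\phi)$ and
\[\Phi\phi\mbox{ is fibered}\quad\Longleftrightarrow\quad\phi\mbox{ is fibered}.\]
If $f$ is regular, one can take $\Phi=f^*$. If $x_{N_1}$ is not decomposable, one can take $\Phi$ to be an isomorphism of the integral cohomology groups.
\end{theorem}

So the norm ball with its fibered faces, and also its volume, are profinite invariants. The proof starts from Liu's theorem and from the profinite invariance of the JSJ decomposition. Each piece is rescaled by its own unit of $\Zh$. The new point is that pieces with essentially different units contribute to independent subspaces of the rational homology.

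\begin{question}
Can $\Phi$ always be chosen to be integral?
\end{question}

The answer is yes if $b_1=1$. It is no as soon as $b_1=2$. In fact the completion does not even determine the smallest norm of a fibration up to a bounded factor.

\begin{theorem}\label{thm:examples}
For every $n$ there are aspherical 3-manifolds $N_1$ and $N_2$ with $\what{\pi_1(N_1)}\cong\what{\pi_1(N_2)}$ such that $N_1$ has an integral fibered class of norm at most $6$, whereas every integral class of $N_2$ has norm $0$ or at least $n$. They can be chosen to be exteriors of two-component links in $S^3$. They can also be chosen to be closed.
\end{theorem}

Theorem~\ref{mainthm} compares two manifolds. One can ask for more, namely for a description of the fibrations inside a single profinite group. By Stallings \cite{St62}, the fibrations of $N$ correspond to the epimorphisms $\pi_1(N)\to\Z$ with finitely generated kernel. The completion has uncountably many epimorphisms onto $\Zh$, and if $b_1(N)\geq2$ most of them are not multiples of integral classes. The next theorem decides for all of them whether the kernel is finitely generated.

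By a \emph{Seifert piece} we mean a JSJ piece that is Seifert fibered over an orbifold of negative Euler characteristic. If there are no JSJ tori, then $N$ is its only piece.

\begin{theorem}\label{thm:fibration}
Let $N$ be an aspherical 3-manifold and let $\omega\colon\what{\pi_1(N)}\to\Zh$ be an epimorphism. The kernel of $\omega$ is topologically finitely generated if and only if both of the following hold.
\begin{enumerate}
\item On each hyperbolic piece $M$ we have $\omega=\mu\phi$ for some $\mu\in\Zx$ and some fibered class $\phi\in H^1(M;\Z)$.
\item For the regular fiber $h$ of each Seifert piece, $\omega(h)$ is the product of a unit of $\Zh$ and a non-zero integer.
\end{enumerate}
\end{theorem}

If $N$ is hyperbolic, the finitely generated closed normal subgroups with quotient $\Zh$ are therefore precisely the completions of the fiber groups. This lets us replace the isomorphism by an epimorphism, and one of the two manifolds by an arbitrary group, still without assuming regularity.

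\begin{corollary}\label{cor:epi}
Let $N$ be a hyperbolic 3-manifold. Let $G$ be a finitely generated group with $b_1(G)=b_1(N)$ which maps onto $\Z$ with finitely generated kernel. Then for every epimorphism $f\colon\what G\to\what{\pi_1(N)}$ we have $f^*=\mu\Phi$ on $H^1(N;\Zh)$, where $\mu\in\Zx$ and $\Phi\colon H^1(N;\Z)\to H^1(G;\Z)$ is an isomorphism.

If $\phi$ is primitive and the kernel of $\Phi\phi$ is generated by $d$ elements, then $\phi$ is fibered and $x_N(\phi)\leq d-1$. If $G=\pi_1(N_1)$ for a 3-manifold $N_1$ and $\Phi\phi$ is fibered, then $x_N(\phi)\leq x_{N_1}(\Phi\phi)$.
\end{corollary}

Most of our work goes into Theorem~\ref{thm:fibration}, and its proof is a count of parameters. A finitely generated kernel forces the twisted Alexander polynomial of any $k$-dimensional representation to vanish at only $O(k)$ characters that factor through $\omega$. If $\omega$ has rank at least two on a hyperbolic piece, we construct a family of such polynomials of dimension about $k^2/2$. Some member of this family then has too many zeros.

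\begin{remark}
\noindent{\bf 1.} The closest precedents for Theorem~\ref{thm:fibration} and Corollary~\ref{cor:epi} are in \cite{JZ20} and \cite[Section~4]{Li23}. There a fibration on one side of a profinite isomorphism or epimorphism is used to find \emph{some} fibered class, or fibered cone, on the other side. We show that for a hyperbolic target the given profinite class is itself a multiple of a fibered class.

\noindent{\bf 2.} The study of fibered cones and polynomial invariants through directed graphs goes back to Fried \cite{Fr82} and McMullen \cite{Mc00}. Extremal sets of orbits were used in finite covers by Liu \cite{Li20,Li23} and Hadari \cite{Ha20}, and Proposition~\ref{prop:loops} is inspired by their work.

\noindent{\bf 3.} The closed manifolds in Theorem~\ref{thm:examples} are instances of a construction of Wilkes \cite[Section~10]{Wi18a}. Our contribution there is the behavior of the norm.
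\end{remark}

Section~\ref{section:prelim} collects the facts we need about profinite completions and JSJ decompositions. In Section~\ref{section:mainthm} we prove Theorems~\ref{mainthm} and~\ref{thm:examples}. Section~\ref{section:loops} contains the geometric part of the proof of Theorem~\ref{thm:fibration}. In Section~\ref{section:tap} we finish that proof and deduce Corollary~\ref{cor:epi}.

\subsection*{Convention.} A hyperbolic 3-manifold is one whose interior has a complete hyperbolic metric of finite volume. Homomorphisms of profinite groups are continuous, and generation in profinite groups is topological generation. Matrices act on row vectors.

\section{Profinite completions and the JSJ decomposition}\label{section:prelim}

\subsection{Isomorphisms of completed lattices}
We write $\what\Q=\Zh\otimes\Q$. In this ring $\Q\cap\Zh=\Z$, and so $\Q\cap\Zx=\{\pm1\}$. We fix a set $\mathcal U\subset\Zx$ of representatives for $\Zx/\{\pm1\}$ with $1\in\mathcal U$.

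Let $L$ and $L'$ be finitely generated free abelian groups and let $F\colon\what L\to\what{L'}$ be an isomorphism. We extend $F$ linearly over $\what\Q$, and for $\lambda\in\mathcal U$ we consider the rational subspace
\[V_\lambda=\{v\in L\otimes\Q\mid\lambda^{-1}F(v)\in L'\otimes\Q\}.\]

\begin{lemma}\label{lem:units}
\begin{enumerate}
\item The sum of the subspaces $V_\lambda$ is direct.
\item For every finite set $\mathcal S\subset\mathcal U$ there is an isomorphism $\Psi\colon L\otimes\Q\to L'\otimes\Q$ of determinant $\pm1$ with $\Psi=\lambda^{-1}F$ on $V_\lambda$ for all $\lambda\in\mathcal S$. If $\mathcal S$ has one element, we can arrange that $\Psi(L)=L'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose not, and take a shortest relation $v_1+\dots+v_m=0$ with $0\neq v_i\in V_{\lambda_i}$ and distinct $\lambda_i$. By minimality $v_1,\dots,v_{m-1}$ are linearly independent. Write $F(v_i)=\lambda_iv_i'$. Then $v_1',\dots,v_{m-1}'$ are independent too, so there is a rational functional $l$ with $l(v_1')=1$ and $l(v_i')=0$ for $1<i<m$. Applying $l\circ F$ to the relation gives $\lambda_1+\lambda_ml(v_m')=0$. Thus the unit $\lambda_1/\lambda_m$ is rational, and so it equals $\pm1$. This is a contradiction.

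(2) Put $V=\bigoplus_{\lambda\in\mathcal S}V_\lambda$. The maps $\lambda^{-1}F$ define a linear map $\Psi_0$ from $V$ onto a subspace $V'$ of $L'\otimes\Q$. The map $F$ carries $V\otimes\what\Q$ onto $V'\otimes\what\Q$. Hence $\dim V=\dim V'$, and $F$ carries $\what{L\cap V}$ onto $\what{L'\cap V'}$. In bases of $L\cap V$ and $L'\cap V'$ this restriction of $F$ has determinant
\[\det(\Psi_0)\cdot\prod_{\lambda\in\mathcal S}\lambda^{\dim V_\lambda}\in\Zx.\]
It follows that $\det(\Psi_0)=\pm1$. If $\mathcal S=\{\lambda\}$, the entries of $\Psi_0$ lie in $\Q\cap\Zh=\Z$. Finally, $L\cap V$ and $L'\cap V'$ are direct summands of $L$ and $L'$, and we extend $\Psi_0$ by any isomorphism between complements.
\end{proof}

\subsection{The JSJ decomposition}
Let $N$ be aspherical. If $\pi_1(N)$ is virtually solvable, then it is virtually polycyclic \cite[Section~1.11]{AFW15}. In that case $x_N=0$, every non-zero class is fibered \cite[Theorem~E]{BNS87}, and there are no hyperbolic or Seifert pieces in our sense. Since 3-manifold groups are residually finite, the completion detects whether we are in this case.

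Otherwise the JSJ tori cut $N$ into hyperbolic pieces, Seifert pieces and twisted $I$-bundles over the Klein bottle. We call the first two kinds \emph{large}. Every JSJ torus is adjacent to a large piece.

\begin{theorem}\label{thm:jsj}
Let $N$ be an aspherical 3-manifold whose group $\pi$ is not virtually solvable.
\begin{enumerate}
\item For $\phi\in H^1(N;\Q)$ we have $x_N(\phi)=\sum_Mx_M(\phi|_M)$, where $M$ runs over the large pieces, and $\phi$ is fibered if and only if all these $\phi|_M$ are fibered. On a Seifert piece with base $B$ and regular fiber $h$ the norm is $|\chi(B)|\cdot|\phi(h)|$, and $\phi$ is fibered there if and only if $\phi(h)\neq0$.
\item Every finite index subgroup of the group of a piece or of a JSJ torus is separable in $\pi$. In particular $\what{\pi_1(M)}$ embeds in $\what\pi$ for each piece $M$, and each finite cover of $M$ is a component of the preimage of $M$ in a finite cover of $N$.
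\item If $N'$ is aspherical and $f\colon\what\pi\to\what{\pi_1(N')}$ is an isomorphism, then there is a bijection $M\mapsto M'$ of the large pieces, preserving their kind, such that $f$ maps $\what{\pi_1(M)}$ onto a conjugate of $\what{\pi_1(M')}$.
\end{enumerate}
\end{theorem}

For (1) see \cite[Proposition~3.5 and Theorem~4.2]{EN85}. The twisted $I$-bundles can be left out, since their norm vanishes and a class which is non-zero on their boundary is fibered on them. For (2) see \cite[Theorem~A]{WZ10} and \cite{AFW15}. Statement (3) is due to Wilton--Zalesskii \cite{WZ17,WZ19} and Wilkes \cite{Wi18b}. It is stated for toroidal boundary in \cite[Section~1.1]{Xu25}. The twisted $I$-bundles are recognized among the pieces by their virtually abelian groups.

\subsection{Isomorphisms between large pieces}
For hyperbolic pieces we use \cite[Theorems~1.2 and~1.3]{Li23}.

\begin{theorem}[Liu]\label{thm:liu}
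Let $M$ and $M'$ be hyperbolic 3-manifolds. Any isomorphism $\what{\pi_1(M)}\to\what{\pi_1(M')}$ induces on first homology modulo torsion a map of the form $\lambda A$, where $\lambda\in\Zx$ and $A$ is an integral isomorphism. The dual map $A^*$ is an isometry of Thurston norms and a bijection of fibered classes.
\end{theorem}

The counterpart for Seifert pieces is known from work of Wilkes \cite{Wi17}. We give a short argument.

\begin{lemma}\label{lem:seifert}
Let $M$ and $M'$ be Seifert manifolds with regular fibers $h,h'$ and with bases $B,B'$ of negative Euler characteristic. Any isomorphism $\what{\pi_1(M)}\to\what{\pi_1(M')}$ sends $h$ to $(h')^\lambda$ for some $\lambda\in\Zx$, and its existence implies $\chi(B)=\chi(B')$.
\end{lemma}

\begin{proof}
Let $Q$ be the orbifold group of $B$. We first show that every closed normal procyclic subgroup $Z$ of $\what Q$ is trivial. Suppose $1\neq z\in Z$. Choose a torsion-free normal subgroup $Q_0\subset Q$ of finite index with $z\notin\what{Q_0}$ and $|\chi(Q_0)|>4$. Let $Q_1\subset Q$ be the subgroup whose closure is generated by $\what{Q_0}$ and $z$. The commutators $[z,\what{Q_0}]$ lie in the procyclic group $Z\cap\what{Q_0}$, so $z-1$ has rank at most one on $H_1(Q_0;\Q)$. We get the contradiction
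\[|\chi(Q_0)|+1\leq b_1(Q_0)\leq b_1(Q_1)+1\leq\tfrac12|\chi(Q_0)|+3.\]

Hence the closure of $\langle h\rangle$ is the largest closed normal procyclic subgroup of $\what{\pi_1(M)}$, and likewise for $M'$. This proves the first claim and shows that the completed orbifold groups are isomorphic. The second claim follows, because $|\chi(B)|$ is the limit of $b_1(Q_0)/[Q:Q_0]$ over the finite index normal subgroups $Q_0$.
\end{proof}

\section{The profinite completion and the Thurston norm}\label{section:mainthm}

\subsection{Proof of Theorem~\ref{mainthm}}
Let $L_i$ be $H_1(N_i;\Z)$ modulo torsion and let $F\colon\what{L_1}\to\what{L_2}$ be induced by $f$. If the groups are virtually solvable, we take for $\Phi$ the dual of the map given by Lemma~\ref{lem:units} with $\mathcal S=\{1\}$. From now on we assume that they are not.

Let $M\subset N_1$ be a large piece, let $M'\subset N_2$ be the corresponding piece, and let $\iota$ and $\iota'$ be the maps on homology induced by their inclusions. Conjugation acts trivially on homology. So Theorem~\ref{thm:liu} and Lemma~\ref{lem:seifert} provide a unit $\lambda_M$ with
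\[F\circ\iota=\lambda_M\,\iota'\circ A\quad\mbox{($M$ hyperbolic)},\qquad F(\iota h)=\lambda_M\,\iota'h'\quad\mbox{($M$ Seifert)}.\]
After changing the sign of $A$ or of $h'$ we have $\lambda_M\in\mathcal U$. Let $W_M\subset L_1\otimes\Q$ be the image of $H_1(M;\Q)$ in the first case and the span of $\iota h$ in the second case. Then $W_M\subset V_{\lambda_M}$.

Let $\mathcal S=\{\lambda_M\mid W_M\neq0\}$, or $\mathcal S=\{1\}$ if this set is empty. Take $\Psi$ from Lemma~\ref{lem:units} and let $\Phi=\Psi^*$. For every large piece we now have $\Psi\circ\iota=\iota'\circ A$, respectively $\Psi(\iota h)=\iota'h'$. Thus for $\phi\in H^1(N_2;\Q)$,
\[(\Phi\phi)|_M=A^*(\phi|_{M'}),\qquad\mbox{respectively}\qquad(\Phi\phi)(h)=\phi(h').\]
By Theorem~\ref{thm:liu} and Lemma~\ref{lem:seifert}, the classes $(\Phi\phi)|_M$ and $\phi|_{M'}$ have the same norm, and one is fibered if and only if the other is. Theorem~\ref{thm:jsj}\,(1) now gives both conclusions for rational classes. The equality of norms extends to real classes by continuity. The statement on fibered classes extends too, because they form the cones on some open top-dimensional faces of the norm ball \cite{Th86}.

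If $f$ is regular, then $V_1=L_1\otimes\Q$, so $\mathcal S=\{1\}$ and $\Psi=F$.

Finally suppose that $\mathcal S$ has more than one element, and pick $\lambda\in\mathcal S$. Write $L_1\otimes\Q=V_\lambda\oplus V'$ with $V'$ containing all the other $V_{\lambda'}$. The term $x_M(\phi|_M)$ depends only on $\phi|_{W_M}$, and it is positive if this restriction is non-zero. So the dual splitting of $H^1(N_1;\Q)$ shows that $x_{N_1}$ is decomposable. Hence, if $x_{N_1}$ is not decomposable, $\mathcal S$ has one element and $\Psi$ can be chosen integral. \qed

\subsection{Proof of Theorem~\ref{thm:examples}}
Let $\L=\Z x\oplus\Z y$. To a pair of odd integers $(q_1,q_2)$ we associate the primitive vectors $h_1=q_1x+2y$ and $h_2=2x+q_2y$, and the norm
\[\|(s,t)\|=|q_1s+2t|+|2s+q_2t|.\]
Fix an odd $q\geq n+2$. We compare the pair $(1,q^2)$ with the pair $(q,q)$, and we mark the objects belonging to the second pair with a prime. We have
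\begin{equation}\label{equ:gap}
\|(1,0)\|=3,\qquad\|(s,t)\|'\geq(q-2)(|s|+|t|).
\end{equation}

For both pairs the two vectors span a subgroup of index $m=q^2-4$. So there are bases $h_1,e$ and $h_1',e'$ of $\L$ with $h_2=ah_1+me$ and $h_2'=a'h_1'+me'$, where $a$ and $a'$ are prime to $m$. Choose $\kappa\in\Zx$ with $\kappa a'\equiv a\bmod m$. The formulas
\[u(h_1)=h_1',\qquad u(e)=\frac{\kappa a'-a}{m}\,h_1'+\kappa e'\]
define an automorphism $u$ of $\what\L$ with $u(h_2)=\kappa h_2'$.

\emph{Links.} Write $S^3$ as the union of two solid tori with meridians $x$ and $y$, and identify the group of their common boundary with $\L$. Consider the link formed by a curve of slope $h_1$ on a concentric torus in the first solid torus and a curve of slope $h_2$ on a concentric torus in the second one. Its exterior has two Seifert pieces. They are cable spaces with fibers $h_1$ and $h_2$, whose bases have Euler characteristic $-\frac12$. By van Kampen's theorem the link group is
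\[\langle\L,a_1,a_2\mid a_1^2=h_1,\ a_2^2=h_2\rangle.\]
The map $u$, together with $a_1\mapsto a_1'$ and $a_2\mapsto(a_2')^\kappa$, defines a homomorphism between the completions of the two link groups. The same recipe applied to $u^{-1}$ and $\kappa^{-1}$ gives its inverse.

If $\phi$ takes the values $s$ and $t$ on the meridians of the link, then $\phi(x)=2s$ and $\phi(y)=2t$. By Theorem~\ref{thm:jsj}\,(1) the Thurston norm of $\phi$ is $\|(s,t)\|$, and the class $(1,0)$ is fibered. We conclude by \eqref{equ:gap}.

\emph{Closed manifolds.} Let $\S$ be a torus with two holes, and orient its boundary curves $c,c^*$ so that they are homologous. For $i=1,2$ extend $h_i$ to a basis $h_i,e_i$ of $\L$. Take a copy $M_i$ of $\S\times S^1$, and identify both of its boundary tori with $\R^2/\L$ so that $h_i$ is the $S^1$-factor and $e_i$ is $c$, respectively $c^*$. Glue $M_1$ to $M_2$ along both tori by these identifications.

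The resulting closed orientable manifold has a map to $\R^2/\L$ which is the identity on both tori. So the values $s=\phi(x)$ and $t=\phi(y)$ of an integral class can be arbitrary integers. The Thurston norm of $\phi$ is $2\|(s,t)\|$, and the classes with $(s,t)=(1,0)$ are fibered. By \eqref{equ:gap} it only remains to compare the completions.

We have $u(h_i)=\lambda h_i'$ and $u(e_i)=\mu e_i'+\nu h_i'$ with $\lambda,\mu\in\Zx$ and $\nu\in\Zh$. There is an automorphism $\sigma$ of $\what{\pi_1(\S)}$ which sends $c$ and $c^*$ to conjugates of their $\mu$-th powers, see \cite[Section~10]{Wi18a}. It comes from the Galois action on an elliptic curve over $\Q$ with two rational points removed, since the cyclotomic character is onto. Choose $\beta\colon\what{\pi_1(\S)}\to\Zh$ with $\beta(c)=\beta(c^*)=1$. Then
\[(g,z)\mapsto(\sigma(g),\lambda z+\nu\beta(g))\]
is an isomorphism $\what{\pi_1(M_i)}\to\what{\pi_1(M_i')}$ which agrees with $u$, up to conjugation, on both boundary groups. So the two graphs of profinite groups are isomorphic. Their profinite fundamental groups are the two completions. \qed

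\section{Directed loops in fibered hyperbolic $3$-manifolds}\label{section:loops}

\subsection{The flow graph}\label{section:graph}
Let $M$ be a hyperbolic 3-manifold with group $\G$, and let $\phi$ be a primitive fibered class with fiber $\S$. The monodromy is pseudo-Anosov. We remove small discs around its singular points in the interior of $\S$. We call the resulting surface $\S^\circ$ and its mapping torus $M^\circ\subset M$.

After replacing the monodromy by a power, there are a train track $\tau\subset\S^\circ$ with trivalent switches and a map $\theta\colon\tau\to\tau$ with the following properties.
\begin{itemize}
\item[(T1)] The track $\tau$ is a deformation retract of $\S^\circ$ and $\theta$ represents the monodromy. So the mapping torus of $\theta$ is homotopy equivalent to $M^\circ$.
\item[(T2)] The map $\theta$ sends switches to switches and train paths to train paths. The image of each branch runs over each branch at least three times.
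\item[(T3)] In the universal cover of $\S$ no train path runs over a branch twice.
\end{itemize}
Indeed, take an invariant track suited to the unstable foliation whose incidence matrix is Perron--Frobenius \cite{PP87}. Compose a power of the carrying map with a map that stretches the middle of each branch over the whole branch. Each removed disc lies in a complementary polygon with at least three cusps. So $\tau$ is also a train track in $\S$, and (T3) follows by the usual index count \cite[Chapter~1]{PH92}. In this section we assume that $\tau$ and $\theta$ exist for the monodromy itself.

Consider the cover of the mapping torus of $\theta$ with deck group $\G$. It consists of copies $\wti\tau_n$, $n\in\Z$, of the preimage of $\tau$ in the universal cover of $\S$, joined by the mapping cylinders of lifts $\wti\theta\colon\wti\tau_n\to\wti\tau_{n+1}$.

We define a directed graph $\wti\GG$. Its vertices are the branches of all the $\wti\tau_n$, and it has an arrow $e\to e'$ if $\wti\theta(e)$ runs over $e'$. A branch of $\wti\tau_n$ has \emph{height} $\hgt(e)=n$. The group $\G$ acts freely with finite quotient, and we choose signs so that $\hgt(ge)=\hgt(e)+\phi(g)$.

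We fix a base vertex $e_0$. For $G\subset\G$ we write $\GG_G=\wti\GG/G$. A \emph{directed loop} in $\GG_G$ is a directed path which starts and ends at the base vertex. It represents an element $g\in G$, and its length is $\phi(g)$.

\begin{lemma}\label{lem:graph}
\begin{enumerate}
\item There is at most one directed path from one given vertex of $\wti\GG$ to another.
\item If $\G'\subset\G$ has finite index, then $\GG_{\G'}$ is strongly connected and its directed loops generate $\G'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number of directed paths of length $n$ from $e$ to $e'$ is the number of times that the train path $\wti\theta^n(e)$ runs over $e'$. By (T3) it is at most one.

(2) At each switch one large half-branch faces two small ones. By (T2) the image of a branch runs over any given branch at a place which is neither its first nor its last step. So each of the two smooth turns at each switch of $\wti\tau_{n+1}$ occurs in the image of some branch of $\wti\tau_n$. As $\wti\tau_{n+1}$ is connected, all its branches lie in one component of the undirected graph $\wti\GG$. Consecutive heights are joined by arrows, so $\wti\GG$ is connected.

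The graph $\GG_\G$ is strongly connected by (T2). In the finite connected cover $\GG_{\G'}$ each arrow therefore lies on a directed cycle, so this cover is strongly connected as well. The fundamental group of a strongly connected graph is generated by directed loops.
\end{proof}

\subsection{Directed paths and geodesics}
We choose a $\G$-equivariant map $\wti\GG\to\HH^3$ under which all arrows become paths of length at most $\delta$, and we do not distinguish vertices from their images. We write $|g|=\dist(e_0,ge_0)$. The following variant of the Morse lemma also covers the case that $M$ has cusps.

\begin{lemma}\label{lem:morse}
For every $D$ there is a constant $C$ with the following property. Let $\ell=[z,z']$ be a geodesic segment in the $D$-neighborhood of the vertex set. Suppose that some directed path starts within $D$ of $z$ and ends within $D$ of $z'$. If $e$ and $e'$ are vertices within $D$ of points $w$ and $w'$ that lie on $\ell$ in this order, then
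\[\hgt(e')-\hgt(e)\geq\dist(e,e')/\delta-C.\]
\end{lemma}

\begin{proof}
Let $c(r)$ be the largest height difference of two vertices at distance at most $r$. It is finite because $\G$ is discrete and $\GG_\G$ is finite. Put $K=c(2D+1)+1$. Suppose two vertices lie within $r$ of $\ell$ and their projections to $\ell$ are at distance $l$. Moving along $\ell$ in steps of length at most one, we see that their heights differ by at most $K(l+1)+2c(r+D)$.

Fix $r\geq D+\delta$ with $\cosh(r-\delta)\geq2K\delta$. Consider a subpath of the directed path with $n\geq2$ arrows, whose endpoints lie within $r$ of $\ell$ and whose other vertices do not. It stays at distance at least $r-\delta$ from $\ell$, so its projection to $\ell$ has length at most $n\delta/\cosh(r-\delta)\leq n/2K$. Its endpoints have height difference $n$. Hence $n\leq n/2+K+2c(r+D)$, and $n$ is bounded in terms of $D$.

So the whole path stays within a bounded distance of $\ell$. Its projection to $\ell$ is continuous and runs from near $z$ to near $z'$. The path therefore contains vertices $v$ and $v'$, in this order, at bounded distance from $e$ and $e'$. The lemma follows from $\hgt(v')-\hgt(v)\geq\dist(v,v')/\delta$.
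\end{proof}

Now let $H_1,\dots,H_4\subset\G$ be convex cocompact subgroups with pairwise disjoint limit sets. A word $g_1\cdots g_m$ with $g_j\in H_{i_j}$ and $i_j\neq i_{j+1}$ is called \emph{$L$-admissible} if $|g_j|\geq L$ for $1<j<m$. There is no condition on the size of the first and the last letter.

\begin{lemma}\label{lem:broken}
There are constants $L_0$ and $D$ such that for every $L_0$-admissible word $g=g_1\cdots g_m$ the segment $[e_0,ge_0]$ lies within $D$ of $\G e_0$ and contains, in this order, points within $D$ of $g_1\cdots g_je_0$ for $j=0,\dots,m$.
\end{lemma}

\begin{proof}
Since the limit sets are disjoint, the Gromov products at $e_0$ of points of $H_ie_0$ with points of $H_je_0$, $i\neq j$, are bounded. So the broken geodesic through the points $g_1\cdots g_je_0$ has bounded Gromov products at its corners. If its inner segments are long enough, it uniformly fellow travels $[e_0,ge_0]$ by the local-to-global principle in hyperbolic spaces, compare \cite{Gi99}. Each of its segments stays uniformly close to $\G e_0$ by convex cocompactness.
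\end{proof}

\subsection{Isolating two directed loops}
The goal of this section is the following proposition.

\begin{proposition}\label{prop:loops}
Let $\omega$ be a homomorphism from $\G$ to a torsion-free abelian group whose image has rank at least two. Then there are a finite cover $M'$ of $M$ with group $\G'$, two disjoint closed oriented surfaces $S_1,S_2$ embedded in the interior of $M'$, with dual classes $\xi_1,\xi_2$, and two directed loops $\g_1,\g_2$ in $\GG_{\G'}$ such that the following hold.
\begin{enumerate}
\item The elements $\omega(\g_1)$ and $\omega(\g_2)$ are linearly independent. Furthermore $\xi_i(\g_j)$ is $1$ for $i=j$ and $0$ otherwise.
\item The class
\[\psi=\phi-\phi(\g_1)\xi_1-\phi(\g_2)\xi_2\]
is positive on every directed loop in $\GG_{\G'}$ that is not a concatenation of copies of $\g_1$ and $\g_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Four subgroups.} By Lemma~\ref{lem:graph} there are directed loops $c_1,c_2$ in $\GG_\G$ with independent images under $\omega$. We can take them loxodromic. Indeed, if $c_1$ is parabolic, choose a directed loop $c$ that moves its fixed point. The trace of $c_1^mc$ is then a non-constant affine function of $m$, and we replace $c_1$ by $c_1^mc$ for large $m$. We treat $c_2$ in the same way. The elements $c_1$ and $c_2$ do not lie in a common cyclic group, so their four fixed points are distinct.

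By \cite[Theorem~1.1]{CF19}, which in the closed case is due to Kahn--Markovic \cite{KM12}, any two geodesic planes in $\HH^3$ at positive distance are separated by an embedded lift of a closed immersed quasi-Fuchsian surface in $M$. Apply this to two planes orthogonal to the axis of $c_i$. We obtain a convex cocompact closed orientable surface group $H_i\subset\G$ acting cocompactly on a properly embedded plane $\Pi_i$, whose limit circle separates the two fixed points of $c_i$.

After translating by a high power of $c_i$, the closure of $\Pi_i$ lies in a small neighborhood of the attracting fixed point of $c_i$. We may then assume that $\Pi_1\cap\Pi_2=\emptyset$ and that
\[H_1,\quad H_2,\quad H_3=\langle c_1\rangle,\quad H_4=\langle c_2\rangle\]
have pairwise disjoint limit sets. With suitable orientations, the axis $\Pi_{2+j}$ of $c_j$ has intersection number $1$ with $\Pi_j$ and $0$ with the other plane. We move the vertices of $\wti\GG$ equivariantly off all translates of the two planes.

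Choose $R$ such that each $\Pi_i$ lies within $R$ of $H_ie_0$. Take $L_0$ and $D\geq R+\delta$ from Lemma~\ref{lem:broken}, and take $C$ from Lemma~\ref{lem:morse}. These lemmas give the following statement.
\begin{itemize}
\item[$(*)$] If $g=g_1\cdots g_m$ is $L_0$-admissible and some directed path runs from within $D$ of $e_0$ to within $D$ of $ge_0$, then $\phi(g_j)\geq|g_j|/\delta-C$ for all $j$.
\end{itemize}
Fix $L>\max\{L_0,2D+2R,\delta C\}$. By residual finiteness there are finite index subgroups $H_i'\subset H_i$ whose non-trivial elements satisfy $|g|\geq L$. Let $\g_1$ and $\g_2$ be the positive powers of $c_1$ and $c_2$ that generate $H_3'$ and $H_4'$. Let $G$ be the group generated by $H_1',\dots,H_4'$. We write its elements as reduced words, that is, as products of non-trivial elements of the $H_i'$ with consecutive letters from different subgroups.

\emph{Step 2. The surfaces.} Suppose $g\in G\setminus H_i'H_j'$. Then each element of $H_igH_j$ is given by an $L$-admissible word with at least one inner letter. By Lemma~\ref{lem:broken} it moves $e_0$ by at least $L-2D>2R$. Hence $\Pi_i\cap g\Pi_j=\emptyset$.

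It follows that $S_1=\Pi_1/H_1'$ and $S_2=\Pi_2/H_2'$ embed disjointly in $\HH^3/G$. It also follows that the only $G$-translates of $\Pi_i$, $i=1,2$, which can meet the axis of $\g_j$ are the planes $\g_j^n\Pi_i$. So the dual classes $\xi_i$ take the values on $\g_1,\g_2$ that are required in (1). They vanish on $H_1'$ and $H_2'$, because the surfaces are disjoint and two-sided. Therefore the homomorphism $\psi\colon G\to\Z$ defined by the formula in (2) satisfies
\[\psi=\phi\mbox{ on }H_1'\mbox{ and }H_2',\qquad\psi=0\mbox{ on }H_3'\mbox{ and }H_4'.\]

\emph{Step 3. Paths in $\GG_G$.} The \emph{weight} of a directed path $p$ in $\GG_G$ is
\[\operatorname{length}(p)-\phi(\g_1)\,(p\cdot S_1)-\phi(\g_2)\,(p\cdot S_2).\]
For a directed loop this is the value of $\psi$. We \emph{mark} the base vertex and the endpoints of all arrows that meet $S_1\cup S_2$. These are finitely many vertices. We claim:
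\begin{itemize}
\item[(a)] A directed loop in $\GG_G$ has positive weight unless it is a concatenation of copies of $\g_1$ and $\g_2$.
\item[(b)] There is an integer $C'\geq1$ such that every directed path between marked vertices has weight at least $-C'$.
\end{itemize}

For (a), write the element represented by the loop as a reduced word. By $(*)$ and the choice of $L$, the class $\phi$ is positive on every letter. So $\psi$ is positive on the word unless all its letters are positive powers of $\g_1$ and $\g_2$. In that case the loop is the corresponding concatenation, by Lemma~\ref{lem:graph}\,(1).

For (b), fix for each marked vertex a lift $v\in\wti\GG$ and an element $h_v\in H_1\cup H_2$ with $\dist(v,h_ve_0)\leq D$. A directed path between marked vertices lifts to a path from some $v$ to some $gv'$ with $g\in G$. Its weight differs from $\psi(g)$ by an amount that depends only on $v$ and $v'$.

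We may assume $g\neq1$, and we write $g$ as a reduced word. In the word $h_v^{-1}gh_{v'}$ we merge $h_v^{-1}$ with the first letter of $g$ if they belong to the same $H_i$, and we do the same at the other end. The result is $L$-admissible, and $(*)$ applies to the path translated by $h_v^{-1}$. So $\phi$ is positive on all letters of $g$ that were not merged. On the at most two merged letters it is at least $-C-|\phi(h_v)|-|\phi(h_{v'})|$. Hence $\psi(g)$ is bounded below, which proves (b).

\emph{Step 4. The finite cover.} Finitely generated subgroups of $\G$ are separable, by the work of Agol \cite{Ag13} and Wise \cite{Wis21}, see \cite{AFW15}. By Scott's criterion \cite{Sc78} there is a finite index subgroup $\G'\supset G$ such that $\HH^3/G\to\HH^3/\G'$ is injective on a compact set containing $S_1$, $S_2$ and all paths in $\GG_G$ of length at most $2C'+1$ that start at a marked vertex. We carry the surfaces and the marked vertices over to this cover, and we define weights in $\GG_{\G'}$ by the same formula. By path lifting, both endpoints of an arrow of $\GG_{\G'}$ that meets $S_1\cup S_2$ are marked.

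Cut a directed loop in $\GG_{\G'}$ into arcs at its visits to marked vertices. An arc of length at most $2C'$ lifts to a path in $\GG_G$ between marked vertices, with the same weight. A longer arc misses the surfaces, so its weight is its length.

If there is no long arc, the loop lifts to a directed loop in $\GG_G$, and (a) applies. If there are $n\geq1$ long arcs, the rest of the loop consists of at most $n+1$ stretches, each of which lifts. By (b) the total weight exceeds $2C'n-C'(n+1)\geq0$. This proves (2).
\end{proof}

\section{Twisted Alexander polynomials and profinite fibrations}\label{section:tap}

\subsection{Counting zeros}
Let $N$ be an aspherical 3-manifold with group $\pi$ and let $\omega\colon\what\pi\to\Zh$ be a homomorphism. We write $\pi_n$ for the kernel of $\pi\to\Zh\to\Z/n$, and $N_n$ for the corresponding cover. If $\ker\omega$ is generated by $d$ elements, then $\what{\pi_n}$ is generated by $d+1$ elements. Having a finitely generated kernel is inherited by the restriction of $\omega$ to any finite cover.

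The group $A=\omega(\pi)$ is free abelian of finite rank. So $\T=\hom(A,\C^*)$ is an algebraic torus with coordinate ring $\C[A]$. Let $\XX\subset\T$ be the group of restrictions of finite order characters of $\Zh$. It separates the elements of $A$, and hence it is Zariski dense. We view the points of $\T$ as characters of $\pi$.

\begin{lemma}\label{lem:upper}
Suppose $\ker\omega$ is generated by $d$ elements. For any representation $\rho\colon\pi\to\gl(k,\C)$ there are at most $(d+1)k$ characters $\chi\in\XX$ with $H_1(N;\rho\otimes\chi)\neq0$.
\end{lemma}

\begin{proof}
Finitely many elements of $\XX$ factor through a common quotient $\pi/\pi_n$. By Shapiro's lemma $H_1(\pi_n;\rho)$ is the direct sum of the $H_1(\pi;\rho\otimes\chi)$ over all characters $\chi$ of $\pi/\pi_n$. By duality it suffices to show that, for any $k$-dimensional representation of $\pi_n$, the space of 1-cocycles has dimension at most $(d+1)k$.

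This space is the kernel of a finite matrix over a finitely generated subring of $\C$ over which the representation is defined. Reducing modulo a maximal ideal does not decrease the dimension of the kernel, and the residue field is finite. A cocycle with values in a finite module extends continuously to $\what{\pi_n}$. So it is determined by its values on $d+1$ generators.
\end{proof}

\begin{lemma}\label{lem:interpolate}
Suppose $\dim\T\geq1$. Let $U\subset\C[A]$ be a finite-dimensional subspace, let $\YY\subset\PP(U)$ be a constructible set of dimension $m$, and let $\XX'\subset\T$ be Zariski dense. Then some member of $\YY$ vanishes at $m$ distinct points of $\XX'$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. We may assume that $\YY$ is irreducible and locally closed. Pick one polynomial in $\YY$ and one in each irreducible component of $\overline\YY\setminus\YY$. Choose $\chi\in\XX'$ at which none of them vanishes. The hyperplane of polynomials vanishing at $\chi$ meets the projective variety $\overline\YY$ in a non-empty set of dimension $m-1$, and it meets $\overline\YY\setminus\YY$ in a set of smaller dimension. So it meets $\YY$ in dimension $m-1$. Apply the inductive hypothesis to this intersection and to $\XX'\setminus\{\chi\}$.
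\end{proof}

\subsection{The restriction to a hyperbolic piece}

\begin{proposition}\label{prop:rankone}
If $\ker\omega$ is finitely generated and $M$ is a hyperbolic piece of $N$, then $\omega(\pi_1(M))$ is cyclic.
\end{proposition}

\begin{proof}
Suppose that this group has rank at least two. We are free to replace $N$ by a finite cover and $M$ by a component of its preimage.

\emph{Step 1. Choice of a cover.} A manifold with a hyperbolic piece is virtually fibered \cite{Ag13,Wis21,PW18}. So we may assume that $N$ has an integral fibered class $\phi$. After passing to a cyclic cover and dividing $\phi$ by its degree, $\phi|_M$ is primitive and the assumptions of Section~\ref{section:graph} hold.

Apply Proposition~\ref{prop:loops}. By Theorem~\ref{thm:jsj}\,(2) the resulting cover $M'$ is a piece of a finite cover of $N$. We now call that cover $N$ and its group $\pi$. The surfaces $S_1$ and $S_2$ are closed, so $\xi_1$, $\xi_2$ and $\psi$ are defined on $\pi$. Recording in order the intersections of a loop with $S_1$ and $S_2$ gives a homomorphism $r$ from $\pi$ to the free group of rank two, whose abelianization is $(\xi_1,\xi_2)$.

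\emph{Step 2. A criterion for non-zero homology.} Write $\GG=\GG_{\G'}$. Choose a lift $\wti v\in\wti\GG$ of each vertex $v$ of $\GG$, taking $e_0$ for the base vertex. An arrow $a\colon v\to v'$ lifts to an arrow $\wti v\to g_a\wti v'$ with $g_a\in\G'$. We orient the branches equivariantly, and we let $\epsilon_a=\pm1$ record the direction in which $\wti\theta(\wti v)$ runs over $g_a\wti v'$. For a representation $\rho$ of $\pi$ let $J(\rho)$ be the block matrix whose $(v,v')$-block is $\sum_{a\colon v\to v'}\epsilon_a\rho(g_a)$.

We claim that there is a finite set $\mathcal E\subset\pi$, on whose elements $\phi$ is non-zero, such that for all $\rho$:
\begin{itemize}
\item[$(**)$] If $\det(1-J(\rho))=0$ and no $\rho(g)$ with $g\in\mathcal E$ has the eigenvalue $1$, then $H_1(N;\rho)\neq0$.
\end{itemize}

Let $X\subset M'$ be the preimage of $M^\circ$. By (T1) the twisted chain complex of $X$ is chain homotopy equivalent to the mapping cone of $1-\wti\theta$ on the twisted chains of the train track. On 1-chains $\wti\theta$ acts by $J(\rho)$. On 0-chains it comes from a self-map of a finite set of switches. There the determinant of $1-\wti\theta$ is a product of terms $\det(1-\rho(g))$ with $\phi(g)>0$, one for each periodic orbit. We put these elements $g$ in $\mathcal E$. If the terms are all non-zero, then $H_1(X;\rho)$ is the cokernel of $1-J(\rho)$.

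Each boundary torus of $X$ carries a loop on which $\phi$ is non-zero. We add these loops to $\mathcal E$. Under the hypothesis of $(**)$ the tori then have trivial twisted homology. So $H_1(X;\rho)$ injects into $H_1(N;\rho)$ by Mayer--Vietoris, and the claim follows.

\emph{Step 3. A large family of polynomials.} Fix $k$. A point $z=(s,t,\sigma)$ of $\C^*\times\C^*\times\gl(k,\C)^2$, where $\sigma$ is viewed as a representation of the free group, defines a representation
\[\rho_z(g)=s^{\phi(g)}\,t^{\psi(g)}\,\sigma(r(g))\]
of $\pi$. Let $P_z\in\C[A]$ be the Laurent polynomial with
\[P_z(\chi)=\det\big(1-J(\rho_z\otimes\chi)\big).\]
All $P_z$ lie in one finite-dimensional subspace $U\subset\C[A]$. We claim that the non-zero ones form a subset of $\PP(U)$ of dimension at least $k(k+3)/2$.

Give the arrow $a$ the exponent $\psi(g_a)$. No directed cycle in $\GG$ has negative total exponent. Otherwise, since $\GG$ is strongly connected, inserting it many times into a directed loop would contradict Proposition~\ref{prop:loops}. So the minimum $n(v)$ of the total exponents of the directed paths from the base vertex to $v$ exists. Conjugating $J$ by the diagonal matrix with blocks $t^{n(v)}$ changes the exponent of $t$ on an arrow $a\colon v\to v'$ to
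\[\psi(g_a)+n(v)-n(v')\geq0.\]
Hence $P_z$ extends regularly to $t=0$. In the same way, using the heights of the $\wti v$, we can make every arrow carry exactly one factor $s$. So $P_z$ tends to $1$ as $s\to0$, and in particular $P_{(s,0,\sigma)}\neq0$ for generic $(s,\sigma)$.

At $t=0$ only the arrows of exponent zero survive, and the determinant is a product over the strongly connected components of the subgraph which they form. Consider the component of the base vertex. Its directed loops are exactly the concatenations of $\g_1$ and $\g_2$. Neither $\g_i$ is a concatenation of two or more of these, since $\xi_1+\xi_2$ takes the value $1$ on it. So $\g_1$ and $\g_2$ are the only loops in this component that do not pass through the base vertex on the way. In particular every directed cycle of the component contains the base vertex.

The part of the matrix belonging to the other vertices of the component is therefore nilpotent. Taking the Schur complement, we see that the component contributes the factor
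\[Q_{s,\sigma}=\det(1-xB_1-yB_2),\qquad B_i=\pm s^{\phi(\g_i)}\sigma(r(\g_i)).\]
Here $x,y\in\C[A]$ are the monomials given by $\omega(\g_1)$ and $\omega(\g_2)$. They are algebraically independent.

The map $\sigma\mapsto(\sigma(r(\g_1)),\sigma(r(\g_2)))$ is dominant, because its differential at the trivial representation is given by the identity matrix $(\xi_i(\g_j))$. A general plane curve of degree $k$ is the zero set of the determinant of a $k\times k$ matrix of linear forms \cite{Di02}, see also \cite[Section~3]{Be00}. So the $Q_{s,\sigma}$ are dense among the polynomials in $x,y$ of degree at most $k$ with constant term $1$. These form a space of dimension $k(k+3)/2$. A non-zero Laurent polynomial has only finitely many divisors in this space. Thus the non-zero $P_{(s,0,\sigma)}$ form a subset of $\PP(U)$ of dimension at least $k(k+3)/2$. They lie in the closure of the set of those with $t\neq0$, and the claim follows.

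\emph{Step 4. The contradiction.} Define $E_z\in\C[A]$ by
\[E_z(\chi)=\prod_{g\in\mathcal E}\det\big(1-\chi(g)\rho_z(g)\big).\]
Since $\phi(g)\neq0$ for $g\in\mathcal E$, varying $s$ shows that $E_z\neq0$ for generic $z$. We restrict to the dense open set of parameters where both $P_z$ and $E_z$ are non-zero.

The polynomial $E_z$ is determined by the characteristic polynomials of the $\rho_z(g)$, $g\in\mathcal E$, that is, by $|\mathcal E|k$ complex numbers. So there is a polynomial $E\neq0$ such that the $P_z$ with $E_z=E$ form a constructible subset of $\PP(U)$ of dimension
\[m\geq k(k+3)/2-|\mathcal E|k.\]
Apply Lemma~\ref{lem:interpolate} to this set and to $\XX'=\{\chi\in\XX\mid E(\chi)\neq0\}$. By $(**)$ we obtain a $k$-dimensional representation $\rho_z$ with $H_1(N;\rho_z\otimes\chi)\neq0$ for $m$ distinct $\chi\in\XX$. The cover $N$ and the set $\mathcal E$ do not depend on $k$. For large $k$ this contradicts Lemma~\ref{lem:upper}.
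\end{proof}

\subsection{Proof of Theorem~\ref{thm:fibration}}
We first note that $\ker\omega$ is finitely generated if the ranks of the groups $\pi_n$ are bounded. Indeed, in any finite quotient of $\what\pi$ the image of $\ker\omega$ equals the image of some $\pi_n$. This settles the virtually polycyclic case, in which conditions (1) and (2) are empty. So we assume that $\pi$ is not virtually solvable. We also note that an element of $\Zh$ generates an open subgroup if and only if it is a unit times a non-zero integer.

Suppose that (1) and (2) hold. Then the image under $\omega$ of the group of each JSJ torus has open closure. So the preimage of the JSJ tori in $N_n$ has a bounded number of components, and the same holds for the pieces. A component over a hyperbolic piece is a surface bundle whose fiber does not depend on $n$. A component over a Seifert piece is Seifert fibered over a cover of the base of bounded degree. A component over a twisted $I$-bundle has a group of rank two. Hence the ranks of the $\pi_n$ are bounded.

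Conversely, suppose that $\ker\omega$ is finitely generated. For a finite cover $N'$ of $N$ we write $N_n'$ for the cover corresponding to $\pi_1(N')\cap\pi_n$. For fixed $N'$ the numbers $b_1(N_n')$ are bounded.

We first show that the image of the group of each JSJ torus has open closure. By Theorem~\ref{thm:jsj}\,(2) there is a finite regular cover $N'$ with the following property. In the graph dual to the preimage of the JSJ tori, the vertices over large pieces have valence at least three, and the other vertices have valence two. This persists in $N_n'$. If the graph for $N_n'$ has $\eta$ edges, then its first Betti number is
\[1+\sum_v\Big(\frac{\operatorname{val}(v)}2-1\Big)\geq1+\frac\eta6,\]
because each edge has an endpoint over a large piece. So $\eta$ is bounded. Hence each JSJ torus has boundedly many preimages in $N_n$, which is what we claimed.

It follows that the image of the group of each piece has open closure. Now let $M'$ be any finite cover of a large piece $M$, and let $M_n'$ be its connected cover determined by $\omega$ modulo $n$. Realize $M'$ in a finite cover $N'$ of $N$. Then $M_n'$ is one of the components obtained by cutting $N_n'$ along a bounded number of tori. By Mayer--Vietoris,
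\begin{equation}\label{equ:bounded}
b_1(M_n')\mbox{ is bounded as $n$ varies.}
\end{equation}

Let $M$ be hyperbolic. By Proposition~\ref{prop:rankone} the group $\omega(\pi_1(M))$ is cyclic, and its closure is open. So $\omega=\mu\phi$ on $M$ with $\mu\in\Zx$ and $0\neq\phi\in H^1(M;\Z)$. Suppose $\phi$ is not fibered. Friedl--Vidussi \cite[Theorem~1.1]{FV13} showed that there is then a finite regular cover $M'$ on which the Alexander polynomial of the pullback of $\phi$ vanishes. This means that the first rational homology of the infinite cyclic cover has a free $\Q[t^{\pm1}]$-summand. So $b_1(M_n')$ is unbounded, contradicting \eqref{equ:bounded}. This proves (1).

Let $M$ be a Seifert piece. Choose a finite cover $M'$ that is a circle bundle over an orientable surface $\S$, and let $h'$ be its fiber. Then $\chi(\S)<0$. The manifold $M_n'$ is a circle bundle over a cover of $\S$, whose degree is the index of the image of $\langle h'\rangle$ in the image of $\pi_1(M')$ in $\Z/n$. By \eqref{equ:bounded} this index is bounded. Since $\omega(\pi_1(M'))$ has open closure, $\omega(h')$ generates an open subgroup. As $h'$ is a power of $h$, so does $\omega(h)$. This proves (2). \qed

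\subsection{Proof of Corollary~\ref{cor:epi}}
On completed first homology modulo torsion, $f$ induces an epimorphism between free $\Zh$-modules of the same rank, and hence an isomorphism. So $f^*$ has an inverse $F\colon H^1(G;\Zh)\to H^1(N;\Zh)$.

Let $\psi\colon G\to\Z$ be an epimorphism with finitely generated kernel. The kernel of $F\psi\colon\what{\pi_1(N)}\to\Zh$ is the image under $f$ of the closure of $\ker\psi$, so it is finitely generated. By Theorem~\ref{thm:fibration}, $F\psi$ is a unit times a primitive fibered class. In particular $\psi$ lies in one of the subspaces $V_\lambda$ associated with $F$.

By \cite{BNS87}, all primitive classes in some non-empty open cone of $H^1(G;\R)$ have finitely generated kernel. By Lemma~\ref{lem:units}\,(1) only finitely many $V_\lambda$ are non-zero, so one of them is all of $H^1(G;\Q)$. Lemma~\ref{lem:units}\,(2) then gives $f^*=\mu\Phi$ with $\Phi$ an integral isomorphism.

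Now let $\psi=\Phi\phi$ be primitive with a kernel generated by $d$ elements. Since $F\psi=\mu^{-1}\phi$, the class $\phi$ is fibered. If $\S$ is its fiber, then the kernel of $F\psi$ is $\what{\pi_1(\S)}$, and this group is generated by $d$ elements. Hence $x_N(\phi)=-\chi(\S)\leq b_1(\S)-1\leq d-1$.

Finally, suppose $G=\pi_1(N_1)$ and $\psi$ is fibered with fiber $\S_1$. Then $\what{\pi_1(\S_1)}$ maps onto $\what{\pi_1(\S)}$. Comparing the first Betti numbers of corresponding $n$-fold covers gives $n\,x_N(\phi)+1\leq n\,x_{N_1}(\psi)+2$. We conclude by letting $n\to\infty$. \qed

\begin{thebibliography}{AFW15}
\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.
\bibitem[AFW15]{AFW15} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.
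\bibitem[Be00]{Be00} A. Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. 48 (2000), 39--64.
\bibitem[BNS87]{BNS87} R. Bieri, W. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.
\bibitem[BF15]{BF15} M. Boileau and S. Friedl, \emph{The profinite completion of 3-manifold groups, fiberedness and the Thurston norm}, arXiv:1505.07799.
\bibitem[CF19]{CF19} D. Cooper and D. Futer, \emph{Ubiquitous quasi-Fuchsian surfaces in cusped hyperbolic 3-manifolds}, Geom. Topol. 23 (2019), 241--298.
\bibitem[Di02]{Di02} A. C. Dixon, \emph{Note on the reduction of a ternary quantic to a symmetrical determinant}, Proc. Cambridge Philos. Soc. 11 (1902), 350--351.
\bibitem[EN85]{EN85} D. Eisenbud and W. Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Ann. of Math. Stud. 110, 1985.
\bibitem[Fr82]{Fr82} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982), 353--371.
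\bibitem[FV13]{FV13} S. Friedl and S. Vidussi, \emph{A vanishing theorem for twisted Alexander polynomials with applications to symplectic 4-manifolds}, J. Eur. Math. Soc. 15 (2013), 2027--2041.
\bibitem[Gi99]{Gi99} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999), 65--72.
\bibitem[Ha20]{Ha20} A. Hadari, \emph{Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers}, Geom. Topol. 24 (2020), 1717--1750.
\bibitem[Han26]{Han26} L. Hanany, \emph{Regularity of profinite isomorphisms of hyperbolic 3-manifolds}, arXiv:2607.04530.
\bibitem[He14]{He14} J. Hempel, \emph{Some 3-manifold groups with the same finite quotients}, arXiv:1409.3509.
\bibitem[JZ20]{JZ20} A. Jaikin-Zapirain, \emph{Recognition of being fibered for compact 3-manifolds}, Geom. Topol. 24 (2020), 409--420.
\bibitem[KM12]{KM12} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012), 1127--1190.
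\bibitem[Li20]{Li20} Y. Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. 33 (2020), 1167--1227.
\bibitem[Li23]{Li23} Y. Liu, \emph{Finite-volume hyperbolic 3-manifolds are almost determined by their finite quotient groups}, Invent. Math. 231 (2023), 741--804.
\bibitem[Mc00]{Mc00} C. McMullen, \emph{Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000), 519--560.
\bibitem[PP87]{PP87} A. Papadopoulos and R. Penner, \emph{A characterization of pseudo-Anosov foliations}, Pacific J. Math. 130 (1987), 359--377.
\bibitem[PH92]{PH92} R. Penner and J. Harer, \emph{Combinatorics of train tracks}, Ann. of Math. Stud. 125, 1992.
\bibitem[PW18]{PW18} P. Przytycki and D. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018), 319--347.
\bibitem[Sc78]{Sc78} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978), 555--565.
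\bibitem[St62]{St62} J. Stallings, \emph{On fibering certain 3-manifolds}, in: Topology of 3-manifolds and related topics, Prentice-Hall, 1962, 95--100.
\bibitem[Th86]{Th86} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986), no. 339, 99--130.
\bibitem[Wi17]{Wi17} G. Wilkes, \emph{Profinite rigidity for Seifert fibre spaces}, Geom. Dedicata 188 (2017), 141--163.
\bibitem[Wi18a]{Wi18a} G. Wilkes, \emph{Profinite rigidity of graph manifolds and JSJ decompositions of 3-manifolds}, J. Algebra 502 (2018), 538--587.
\bibitem[Wi18b]{Wi18b} G. Wilkes, \emph{Profinite completions, cohomology and JSJ decompositions of compact 3-manifolds}, New Zealand J. Math. 48 (2018), 101--113.
\bibitem[WZ10]{WZ10} H. Wilton and P. Zalesskii, \emph{Profinite properties of graph manifolds}, Geom. Dedicata 147 (2010), 29--45.
\bibitem[WZ17]{WZ17} H. Wilton and P. Zalesskii, \emph{Distinguishing geometries using finite quotients}, Geom. Topol. 21 (2017), 345--384.
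\bibitem[WZ19]{WZ19} H. Wilton and P. Zalesskii, \emph{Profinite detection of 3-manifold decompositions}, Compos. Math. 155 (2019), 246--259.
\bibitem[Wis21]{Wis21} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, 2021.
\bibitem[Xu25]{Xu25} X. Xu, \emph{Profinite almost rigidity in 3-manifolds}, Adv. Math. (2025), arXiv:2410.16002.
\bibitem[Xu26]{Xu26} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\C)$}, arXiv:2608.07350.
\end{thebibliography}

\end{document}
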